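# Polynomial Optimization on the Stiefel Manifold: from oracle complexity to the running-time exponent 4/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time needed to find an $\varepsilon$-critical point of an explicitly given polynomial on the Stiefel manifold. Landing methods take $\mathcal O(\varepsilon^{-2})$ iterations, a rate whose optimality rests on black-box lower bounds that do not apply to explicit problems. We show that, up to factors polynomial in the input length, the right rate is $\varepsilon^{-4/3}$. It is attained by a deterministic algorithm. Under the strong exponential time hypothesis and a standard cryptographic assumption, no algorithm has a smaller exponent, even for quadratic objectives. The core of the result is unconditional: the exponent for second-order critical points is exactly $4/3$ times the exponent of generic local search, and the exponent for first-order points is at least $4/3$ times that of following a verifiable line. The lower bound also holds for coercive quartics on $\mathbb R^n$. Hence the faster rates of tensor methods of order four and higher cannot be realized as running times.

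**Keywords:** constrained optimization, non-convex optimization, Stiefel manifold, tensor methods, fine-grained complexity

## 1 Introduction

Given a polynomial $f:\mathbb R^{n\times p}\to\mathbb R$ of bounded degree, we are interested in the problem
$$
\min_{X\in\mathcal M} f(X),\qquad \mathcal M:=\{X\in\mathbb R^{n\times p}: X^\top X=I\}. \tag{1}
$$
Eigenvalue and Procrustes problems have this form with $f$ quadratic. Joint diagonalization and kurtosis-based independent component analysis have it with $f$ quartic. Global minimization is NP-hard (Lai et al., 2025), so algorithms aim at critical points.

Riemannian gradient descent reaches an $\varepsilon$-critical point in $\mathcal O(\varepsilon^{-2})$ iterations (Boumal et al., 2019). Schechtman et al. (2023) obtain the same rate without retractions, for a family of methods containing the `landing` algorithm of Ablin and Peyré (2022). They conclude from the lower bound of Carmon et al. (2020) that these methods are near-optimal.

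That lower bound concerns a function hidden behind an oracle, and it leaves the cost of (1) open. With derivatives of order $q$, the number of oracle calls falls to $\mathcal O(\varepsilon^{-(q+1)/q})$, in Euclidean space (Birgin et al., 2017) and on manifolds (Agarwal et al., 2021; Gutman and Lobo, 2026). For a polynomial, a single call of high enough order reveals everything. The remaining obstacle is computation. The best Euclidean running time we know of is $\mathrm{poly}(n)\,\tilde{\mathcal O}(\varepsilon^{-4/3})$, due to Hinder (2018). Hollender and Zampetakis (2023) list the computational complexity of higher-order methods as an open question.

Existing hardness results for explicit functions concern exponentially small $\varepsilon$. Finding a KKT point is CLS-complete, even for quadratic programs on a box (Fearnley et al., 2022, 2024). Unconstrained and second-order variants are PLS-complete (Hollender and Zampetakis, 2023; Kontogiannis et al., 2026). Ahmadi and Hall (2026) prove NP-hardness for polynomials on $\mathbb R^n$ with no bound on their scale. None of these results identifies a power of $1/\varepsilon$.

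In this work we identify it. We encode $T$ steps of a verifiable computation in a problem of dimension polynomial in $\log T$ and in the size of the circuits, at accuracy about $T^{-3/4}$. The variables form a hierarchy of checkpoints. A variable carrying energy $w$ lives at the length scale $w^{1/4}$, which keeps the coefficients of a quartic bounded. The lightest variables carry energy about $1/T$, so their gradients have size about $T^{-3/4}$.

Geometrically separated weights are classical in such reductions (Schäffer and Yannakakis, 1991; Fearnley et al., 2024), and nested checkpoints go back to Bennett (1989). The new point is that the weights span a range of only $T^{1+\delta}$, for any $\delta>0$, and that no spurious critical point appears at any scale.

**Main contributions.**

- We extend Hinder's rate to (1) with a short deterministic algorithm, which reduces the problem to local search with $\mathrm{poly}\cdot\varepsilon^{-4/3}$ steps; see Section 3.2.
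- We prove reductions in the opposite direction that lose nothing in the exponent, already for quadratic $f$; see Theorem 1 and Sections 4 and 5. This is our main result.
- We deduce from two standard assumptions that the exponent is exactly $4/3$; see Corollary 3.
- We obtain the same barrier for unconstrained quartics, and thus for tensor methods of every order; see Theorem 4.

**Notations.** The norm $\|\cdot\|$ is the Euclidean or Frobenius norm. The symbol $\mathrm{poly}$ denotes a quantity bounded by a fixed polynomial in the bit length of the instance at hand, and it may change from line to line. When parameters are chosen one after another, a bound $\mathrm{poly}$ used to choose a parameter does not depend on that parameter or on later ones.

**Submanifolds.** We give $\mathcal M$ the metric of the ambient space. We write $\operatorname{Grad} f$ and $\operatorname{Hess} f$ for the Riemannian gradient and Hessian. If $R$ is a smooth map from a Euclidean domain into $\mathcal M$, then
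$$
\nabla^2(f\circ R)[a,a]=\operatorname{Hess} f[DR\,a,DR\,a]+\langle \operatorname{Grad} f,D^2R[a,a]\rangle . \tag{2}
$$

## 2 Problem formulation and preliminaries

Fix a degree $D$, and let $X_0$ consist of the first $p$ columns of the identity. An instance of $\mathrm{Crit}_1(D)$ consists of $n\ge p$, the full list of coefficients of a polynomial $f$ of degree at most $D$, and a rational $\varepsilon\in(0,1)$. The coefficients are rationals in $[-1,1]$. The task is to output a rational matrix within distance $\varepsilon$ of some $X\in\mathcal M$ with
$$
\|\operatorname{Grad} f(X)\|\le\varepsilon,\qquad f(X)\le f(X_0). \tag{3}
$$
The second condition holds for any descent method. Theorem 4 shows what remains without it.

The problem $\mathrm{Crit}_2(D)$ also requires $\operatorname{Hess} f(X)\succeq-\varepsilon^{2/3}I$. We let $e_j(D)$ be the infimum of the numbers $e\geq 0$ such that a bounded-error randomized algorithm solves $\mathrm{Crit}_j(D)$ in time $\mathrm{poly}\cdot\varepsilon^{-e}$.

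We compare these with two discrete problems. Both take as input an integer $T$ in binary, Boolean circuits $\mathsf{Ver}(i,x)$ and $\mathsf{Next}(i,x)$, and a string $x_0$ with $\mathsf{Ver}(0,x_0)=1$. Consider three kinds of solution:

- **(a)** a string $x$ with $\mathsf{Ver}(T,x)=1$;
- **(b)** a pair $(i,x)$ with $i<T$, $\mathsf{Ver}(i,x)=1$ and $\mathsf{Ver}(i+1,\mathsf{Next}(i,x))=0$;
- **(c)** an index $i\le T$ and strings $x\ne x'$ with $\mathsf{Ver}(i,x)=\mathsf{Ver}(i,x')=1$.

*Local search* (LS) asks for a solution of kind (a) or (b). *Verifiable line* (VL) accepts all three kinds. Let $\theta_{\rm LS}$ and $\theta_{\rm VL}$ be the infima of the $\theta\geq0$ for which they can be solved in randomized time $\mathrm{poly}\cdot T^\theta$. Iterating $\mathsf{Next}$ shows that $\theta_{\rm VL}\le\theta_{\rm LS}\le1$.

**Example 1 (Local search).** Take any problem in PLS (Johnson et al., 1988) whose cost has values in $\{0,\dots,T\}$. Let $\mathsf{Next}$ be its improvement rule, and let $\mathsf{Ver}(i,x)$ test whether $x$ has cost at most $T-i$. Every solution of LS is a local optimum. So $\theta_{\rm LS}<1$ would give a polynomial shortcut for all local search problems at once.

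**Example 2 (Verifiable computation).** If the state of a computation after $i$ steps has a unique short certificate, VL asks for the final state. This is a total version of the sink-of-verifiable-line problem (Bitansky et al., 2015; Choudhuri et al., 2019; Fearnley et al., 2020).

## 3 Main results

### 3.1 The running-time exponent

Our first theorem uses no assumption.

**Theorem 1.** *For every $D\ge2$,*
$$
\tfrac43\,\theta_{\rm VL}\;\le\; e_1(D)\;\le\; e_2(D)\;=\;\tfrac43\,\theta_{\rm LS}\;\le\;\tfrac43 .
$$

If P = NP, all these exponents vanish, so an assumption is needed to evaluate them. We use the following two.

**A1 (Strong exponential time hypothesis).** For every $\delta>0$ there is $k$ such that no bounded-error randomized algorithm solves $k$-SAT on $n$ variables in time $\mathcal O(2^{(1-\delta)n})$.

**A2 (Correlation-intractable hashing).** There are $\delta\in(0,1)$ and a keyed hash family with the following properties, for all large $\lambda$ and all $t\le2^{\lambda^\delta}$.

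- i) The hash maps strings of a given length at most $t$ to $\lambda$ bits. Sampling a key and evaluating the hash take time $(\lambda t)^{\mathcal O(1)}$.
- ii) Fix any circuit $R$ of size at most $t$. A circuit of size at most $2^{\lambda^\delta}$ that receives a random key finds $z$ with $\mathsf{Hash}(z)=R(z)$ with probability at most $2^{-\lambda^\delta}$.

A1 is the randomized form of the hypothesis of Impagliazzo and Paturi (2001). Hash families as in A2 are constructed from the learning-with-errors assumption by Peikert and Shiehian (2019). The subexponential level of security corresponds to the subexponential form of that assumption, as in Jawale et al. (2021).

**Theorem 2.** *Assume A1–A2. Then $\theta_{\rm VL}=\theta_{\rm LS}=1$.*

The proof adapts the construction of Choudhuri et al. (2019) so that the line is hardly longer than an exhaustive search. It is given in Appendix A.2.

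**Corollary 3.** *Assume A1–A2. Then $e_1(D)=e_2(D)=4/3$ for every $D\ge2$.*

The degree cannot be lowered, because linear objectives are minimized by a singular value decomposition. The next theorem drops the condition $f(X)\le f(X_0)$. Coefficients are still in $[-1,1]$.

**Theorem 4.**

1. *Finding any point with $\|\nabla F(x)\|\le\varepsilon$, for a coercive quartic $F$ on $\mathbb R^n$ with $F(0)-\inf F\le1$, has exponent at least $\frac43\theta_{\rm VL}$.*
2. *For odd $D\ge9$, finding any point of the sphere with $\|\operatorname{Grad} f\|\le\varepsilon$, for $f$ of degree at most $D$, has exponent at least $\frac43\cdot\frac{D-7}{D-4}\,\theta_{\rm VL}$.*

On the first class, the method of order $q\ge4$ of Birgin et al. (2017) stops after $\mathcal O(\varepsilon^{-(q+1)/q})$ iterations. Under A1–A2, its subproblems therefore cannot be solved in polynomial time, even on average over a run.

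### 3.2 Algorithm

The next proposition describes one iteration. Its rate is that of Hinder (2018). The idea of trying opposite steps, so that odd Taylor terms cancel, comes from Carmon et al. (2017).

**Proposition 5.** *There is $\Delta=\varepsilon^{4/3}/\mathrm{poly}$ with the following property. Given $X\in\mathcal M$, one can compute in deterministic polynomial time, to any polynomial number of bits, a point $X'\in\mathcal M$ such that either*

1. *$f(X')\le f(X)-2\Delta$, or*
2. *$f(X')\le f(X)$, $\ \|\operatorname{Grad} f(X')\|\le\varepsilon$ and $\operatorname{Hess} f(X')\succeq-\varepsilon^{2/3}I$.*

**Proof.** For $v$ tangent at $X$, put $R(v)=(X+v)(I+v^\top v)^{-1/2}$ and $\varphi=f\circ R$. On a ball of small absolute radius, $\|DR^{-1}\|\le2$, $D^2R$ is bounded by an absolute constant, and $\|\nabla^4\varphi\|\le\Lambda$ with $1\le\Lambda=\mathrm{poly}$. Let $\mu=c\,\varepsilon^{2/3}$, with $c$ a small absolute constant. Let $H=\nabla^2\varphi(0)$ and $d=\dim\mathcal M$.

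*Negative curvature.* Suppose that $H$ has an eigenvalue at most $-\mu/2$. Take a corresponding eigenvector $v$ with $\|v\|^2=\mu/\Lambda$. The average of $\varphi(v)$ and $\varphi(-v)$ is at most $\varphi(0)-\mu^2/(5\Lambda)$, so we are in case 1.

Otherwise $A=H+\mu I\succeq(\mu/2)I$. Set
$$
v=\frac{\mu}{\sqrt\Lambda}A^{-1/2}z,\qquad \psi(z)=\frac{\Lambda}{\mu^2}\Big(\varphi(v)-\varphi(0)+\frac\mu2\|v\|^2\Big).
$$
Then $\|v\|^2\le2\mu\|z\|^2/\Lambda$, $\nabla^2\psi(0)=I$, and $\|\nabla^4\psi\|\le4$ for $\|z\|\le3$. Any such $z$ with $\psi(z)\le-1/\mathrm{poly}$ gives case 1. Write $b=\nabla\psi(0)$ and $\mathcal T=\nabla^3\psi(0)$.

*Large third derivative.* Suppose that $|\mathcal T_{ijk}|\ge80$ for some entry in an orthonormal basis. By polarization, one of the vectors $z=\pm e_i\pm e_j\pm e_k$ has $|\mathcal T[z,z,z]|/6\ge80$. The odd function $o(z)=b^\top z+\mathcal T[z,z,z]/6$ then satisfies $|o(z)-2o(z/2)|\ge60$. So $o\le-20$ at one of the points $\pm z,\pm z/2$. There, $\psi\le-20+9/2+81/6=-2$.

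Otherwise $\frac12I\preceq\nabla^2\psi\preceq\frac32I$ on the ball of radius $\tau=1/(200d^{3/2})$.

*Large gradient.* If $\|b\|\ge\tau/4$, then $\psi(-\tau b/(4\|b\|))\le-\tau^2/64$.

*Small gradient.* If $\|b\|<\tau/4$, the map $z\mapsto z-\nabla\psi(z)$ is a $\frac12$-contraction of this ball into itself. Its fixed point minimizes $\psi$ on the ball. The corresponding $v$ satisfies
$$
\varphi(v)\le\varphi(0),\qquad \|\nabla\varphi(v)\|=\mu\|v\|\le\sqrt2\,\mu^{3/2},\qquad \nabla^2\varphi(v)\succeq-\mu I .
$$
By (2), $X'=R(v)$ satisfies case 2 when $c$ is small.

Deciding the three tests with a small relative error changes only the constants. The matrix $A$ has condition number at most $\mathrm{poly}/\varepsilon$. Polynomially many bits therefore suffice. ∎

**Proof of the upper bound in Theorem 1.** Represent a point of $\mathcal M$ as the polar factor of a matrix $Y$ with $\|Y^\top Y-I\|\le1/2$ and entries of a fixed polynomial length. Let $\tilde f(Y)$ be a polynomial-time approximation of $f$ at that point, with error at most $\Delta/8$.

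Let $\mathsf{Ver}(0,\cdot)$ accept only $X_0$. For $i\ge1$, let $\mathsf{Ver}(i,Y)$ accept such a matrix when $\tilde f(Y)\le\tilde f(X_0)-i\Delta/2$. Let $\mathsf{Next}$ apply Proposition 5 and round the result, changing $f$ by at most $\Delta$.

Since $|f|\le\mathrm{poly}$ on $\mathcal M$, there is no solution of kind (a) for a suitable $T=\mathrm{poly}\cdot\varepsilon^{-4/3}$. At a solution of kind (b), case 1 cannot occur, so case 2 solves $\mathrm{Crit}_2(D)$. Thus $e_1(D)\le e_2(D)\le\frac43\theta_{\rm LS}$. ∎

## 4 Encoding a line: an energy with nested checkpoints

Fix a constant $B\geq16$ that is a power of $16$, and an instance of LS or VL. Choose $K\ge1$ with $T\le B^K\le BT$. We may assume that $T=B^K$: beyond the original length, keep the last verifier and let $\mathsf{Next}$ be the identity.

**Records.** The *label* of $i\in\{1,\dots,T\}$ is the word $(j_K,\dots,j_1)\in\{1,\dots,B\}^K$ with $i=1+\sum_k(j_k-1)B^{k-1}$. We write each digit as $B$ bits, exactly one of which is $1$.

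Take a circuit that checks this format, decodes $i$ and evaluates $\mathsf{Ver}(i,x)$. A *record* consists of a label, a string $x$, and the values of all gates in an accepting run of this circuit. Records have length $N=\mathrm{poly}$ and are the satisfying assignments of a 3-CNF formula. A record is determined by $(i,x)$.

**Auxiliary functions.** Fix two piecewise polynomial functions of class $C^{20}$.

- The step $\chi$ vanishes on $(-\infty,0]$, equals $1$ on $[1,\infty)$, and satisfies $0\le\chi'\le2$.
- The double well $\omega\ge0$ vanishes within distance $1/8$ of $\{0,1\}$. It is convex on each of the two intervals within distance $1/4$ of $\{0,1\}$, and $\omega\ge1$ at distance $1/4$ or more.

Put $\sigma(y)=\chi(2y-\frac12)$, which rounds $y$ and is constant on each of these two intervals. For a small $\vartheta>0$, put $\rho(t)=\int_0^t\chi(\tau/\vartheta)\,d\tau$. Thus $\rho=0$ on $(-\infty,0]$ and $\rho'=1$ on $[\vartheta,\infty)$.

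**Variables.** There are levels $k=0,\dots,K$. Level $k$ has a real *clock* $t_k$ and *cells* $j=1,\dots,J_k$. Each cell has a real *register* $y_{k,j}$, which the other cells read only through the *signals*
$$
a_{k,j}=\chi(t_k-3j-1),\qquad z_{k,j}=a_{k,j}\,\sigma(y_{k,j}).
$$
Here $\sigma$ acts coordinatewise, and $a_{k,0}=1$. Each cell also has a *proposal* $\pi_{k,j}$ and a *penalty*
$$
P_{k,j}=\sum_{y\text{ coordinate of }y_{k,j}}\omega(y)+\text{(sum of the checks of the cell)} .
$$
A *check* is a polynomial in a few coordinates of $\sigma(y_{k,j})$ and a few signals, with values in $[0,1]$. On Boolean arguments it equals $0$ if a stated condition holds, and $1$ otherwise.

**Levels $k\ge1$.** Here $J_k=B$ and $y_{k,j}\in\mathbb R^N$. The checks of cell $(k,j)$ express the following conditions.

- The register is a record. There is one check per clause.
- Digit $k$ of its label is $j$, and all lower digits are $B$.
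- If $j\ge2$, the bits of the higher digits agree with those of $z_{k,j-1}$.
- If $j=1$, the higher digits agree with the higher clocks. For $l>k$ and $1\le m\le B$, the check is $(a_{l,m-1}-a_{l,m})(1-\sigma(y))$, where $y$ is the coordinate stating that digit $l$ equals $m$.

Only the first cell of such a level reads the higher clocks. This is what will let the weights grow linearly in $B$ from one level to the next. For $k\ge2$, the proposal is $\pi_{k,j}=z_{k-1,B}$.

**Level $0$.** This level evaluates a Boolean circuit of fan-in two, whose inputs are the signals of the levels $k\ge1$. The circuit works as follows.

1. It reads from the signals $a$ the label with digits $j_k=1+\sum_{m=1}^Ba_{k,m}$. Let $i$ be its index.
2. If $i=1$, it takes $x=x_0$. Otherwise it takes $x$ from $z_{k,j_k-1}$, where $k$ is the lowest level with $j_k>1$.
3. It outputs the label of $i$, the string $\mathsf{Next}(i-1,x)$, and the gate values of the verifying circuit on this pair.

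Its behaviour on malformed inputs is arbitrary. Level $0$ has one cell for each gate, in topological order, with a scalar register. The proposal $\pi_{0,j}$ is the multilinear extension of gate $j$, applied to the signals that feed it. The only check is $(\sigma(y_{0,j})-\pi_{0,j})^2$. The proposal of every cell of level $1$ is the vector of signals $z_{0,j}$ of the output gates.

**The energy.** Let $w_0=1$, let $w_1=\mathrm{poly}$ be a large power of $16$, and let $w_{k+1}=16^3Bw_k$ for $k\ge1$. Then
$$
w_K\le\mathrm{poly}\cdot T^{1+12/\log_2B}. \tag{4}
$$
For a small $\mu>0$, define
$$
E=\sum_{k=0}^Kw_k\Big[-t_k+\sum_{j=1}^{J_k}\Big(2\rho(t_k-3j)\,P_{k,j}+\mu\|y_{k,j}-\pi_{k,j}\|^2\Big)\Big]. \tag{5}
$$
Each clock is pushed forward, and any wrong register that it has passed pushes it back. A register that has not been passed follows its proposal.

Write $u$ for the vector of all variables, and $w(i)$ for the weight of the level of $u_i$. Put $R_i=3J_k+2$ for the clock $t_k$, and $R_i=2$ for register coordinates. Let $\mathcal D=\{u:|u_i|\le R_i+1\text{ for all }i\}$. A *wall* is a function $\sum_iw(i)b_i(u_i)$ in which each $b_i$ is $C^2$, vanishes on $[-R_i,R_i]$, and satisfies $u_ib_i'(u_i)\ge0$.

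We call $u$ *$\eta$-critical* for a function $G$ if $|\partial_iG(u)|\le\eta\,w(i)$ for all $i$. We call it *$\eta$-stable* if, in addition, $\nabla^2G(u)\succeq-\eta\operatorname{diag}(w(i))$. We say that $u$ *yields* a solution if one can be computed in polynomial time from any approximation of $u$ with error at most $1/8$ in each coordinate.

**Proposition 6.** *There are $w_1=\mathrm{poly}$ and $\mu,\vartheta,\eta=1/\mathrm{poly}$ such that the following holds for every wall $W$. Every $\eta$-critical point $u\in\mathcal D$ of $E+W$ yields a solution of VL. If it is $\eta$-stable, it yields a solution of LS.*

**Proof.** We choose $w_1,\mu,\vartheta,\eta$ in this order. Let $J=\max_kJ_k$. We require $N\mu\le1/(16J)$, $\vartheta\le1/2$ and $\eta\le\mu$.

We first show that, on $\mathcal D$,
$$
\partial_{t_k}E=w_k\Big[-1+2\sum_j\rho'(t_k-3j)P_{k,j}+e_k\Big],\qquad|e_k|\le\tfrac14 . \tag{6}
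$$
The term $w_ke_k$ collects the dependence on $t_k$ through signals. There are four sources.

- *Checks of level $k$.* Cell $j$ reads only earlier cells of its own level. Their factors $a_{k,m}$ equal $1$ wherever $\rho(t_k-3j)\ne0$, so these checks contribute nothing.
- *Checks of the levels $1\le l<k$.* Only the first cell contributes. At most one $a_{k,m}$ varies at a time, so $|\partial_{t_k}P_{l,1}|\le4$. Also $\rho(t_l-3)\le3B$. The total is at most $24B\sum_{1\le l<k}w_l\le w_k/16$.
- *Checks of level $0$, when $k\ge1$.* They contribute at most $\mathrm{poly}$, which is at most $w_k/16$ when $w_1$ is large.
- *Proposals.* Only those of levels $0$ and $k+1$ depend on $t_k$. They contribute at most $\mathrm{poly}\cdot\mu w_k$, which is at most $w_k/16$ when $\mu$ is small.

This proves (6).

Let $u\in\mathcal D$ be $\eta$-critical. Round the registers of the levels $k\ge1$ and the string of output gates. Keep the strings that are records, together with $(0,x_0)$. If this list contains a solution of kind (b), we are done. In the VL case we are also done if it contains one of kind (c). We assume that this does not happen, and show that the list contains a solution of kind (a).

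Call a cell *sound* if its coordinates are at distance less than $1/4$ from $\{0,1\}$, the signals read by its checks are Boolean, and its checks vanish. Say that level $l\ge1$ *waits at $j_l\in\{1,\dots,B\}$* if $t_l\in[3j_l,3j_l+1)$ and its cells $1,\dots,j_l-1$ are sound. All signals of a waiting level are Boolean, and $a_{l,m}=1$ exactly when $m<j_l$.

> **Claim.** If all levels above $k$ are waiting, then $t_k>3J_k+2$ and all cells of level $k$ are sound.

For $k=K$ the hypothesis is empty. Cell $(K,B)$ then holds a record of index $T$, which is a solution of kind (a). We prove the claim by induction on $k$, starting from $k=0$. Write $t=t_k$.

*Step 1: every cell with $t\ge3j+\vartheta$ is sound.* Here $\rho'(t-3j)=1$ and $\partial_tW\ge0$. If $P_{k,j}\ge1$, then (6) gives $\partial_t(E+W)\ge3w_k/4$, which is excluded. So $P_{k,j}<1$ for all these cells, and their coordinates are at distance less than $1/4$ from $\{0,1\}$. The arguments of their checks are therefore Boolean, and the checks vanish.

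*Step 2: every cell with $t\ge3j+1$ has $P_{k,j}\le1/(16J)$.* Let $y$ be one of its coordinates and $\pi$ the matching coordinate of its proposal. Since $\sigma$ is locally constant at $y$, criticality reads
$$
|2\rho(t-3j)\,\omega'(y)+2\mu(y-\pi)|\le\eta. \tag{7}
$$
As $2\rho(t-3j)\ge1$ and $|y-\pi|\le5/4$, we get $|\omega'(y)|\le4\mu$. By convexity, $\omega(y)\le|\omega'(y)|/4\le\mu$. Summing over the coordinates gives the bound.

*Step 3: the same bound holds for a cell with $3j\le t<3j+1$.* The earlier cells are sound by Step 1. We first show that $\pi_{k,j}$ is a Boolean string that passes the checks of the cell.

For $k=0$ this is immediate. For $k\ge1$, level $k$ waits at $j_k=j$, so the claim applies to level $k-1$.

- If $k\ge2$, cell $(k-1,B)$ holds a record with label $(j_K,\dots,j_k,B,\dots,B)$. This is the required label.
- If $k=1$, level $0$ has evaluated its circuit correctly. The cell from which it took $x$, if any, holds a record of index $i-1$. Since the list contains no solution of kind (b), the output is a record with label $(j_K,\dots,j_1)$.

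The signal $z_{k,j}$ vanishes near $u$, so no other cell exerts a force on $y_{k,j}$. There are three cases.

(i) *Suppose $t\le3j+\vartheta$.* The wall pushes each coordinate $y$ towards its proposal $\pi\in\{0,1\}$, and $\rho(t-3j)\le\vartheta$. Hence $2\mu|y-\pi|\le\eta+\mathrm{poly}\cdot\vartheta$. For small $\vartheta$ and $\eta$ this gives $|y-\pi|\le1/8$, so $P_{k,j}=0$.

(ii) *Suppose $t>3j+\vartheta$ and $y_{k,j}$ rounds to $\pi_{k,j}$.* The cell is sound, so (7) holds. Its two terms have the same sign. Hence $|y-\pi|\le\eta/(2\mu)\le1/8$, and again $P_{k,j}=0$.

(iii) *Suppose $t>3j+\vartheta$ and $y_{k,j}$ rounds to another string.* As the cell is sound, we have $k\ge1$, and the list contains two different records with the same label. In the VL case this was excluded.

In the LS case, suppose that $P_{k,j}>1/(16J)$. Then some coordinate $y$ has $|\omega'(y)|\ge1/(4JN)$. Near $u$ all signals $a_{k,m}$ are constant and all ramps of level $k$ are affine. So the Hessian of $E+W$ in the variables $(t,y)$ is
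$$
w_k\begin{pmatrix}0&2\omega'(y)\\2\omega'(y)&2\rho(t-3j)\,\omega''(y)+2\mu\end{pmatrix}.
$$
The entries of this matrix are bounded by a constant, so the Hessian has an eigenvalue at most $-c\,w_k/(JN)^2$. This contradicts stability when $\eta$ is small.

*Step 4.* Cells with $t<3j$ do not contribute to the sum in (6). By Steps 2 and 3,
$$
\partial_tE\le w_k\big(-1+\tfrac18+\tfrac14\big)=-\tfrac58w_k .
$$
Criticality forces $\partial_tW>0$, hence $t>3J_k+2$. By Step 1, all cells of level $k$ are sound. ∎

## 5 From the energy to the Stiefel manifold

We next replace $E$ by a quartic, while keeping the scales separated.

**Proposition 7.** *One can compute in polynomial time numbers $\kappa,\eta_1=1/\mathrm{poly}$ and a polynomial $G$ in $m=\mathrm{poly}$ variables. Its variables include those of $E$, each has a weight $w(i)\in\{w_0,\dots,w_K\}$, and the following holds.*

1. *$G(u)=G_1(u)+G_2(u_1^2,\dots,u_m^2)$, where $G_1$ has degree at most two, $G_1(0)=0$, and $G_2$ is a quadratic form with nonnegative coefficients. The coefficient of $u_i^4$ is at least $\kappa\,w(i)$.*
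2. *The coefficient of each monomial is at most $\mathrm{poly}$ times the smallest weight of its variables, in absolute value.*
3. *Every $\eta_1$-critical point of $G$ in $\mathbb R^m$ yields a solution of VL. Every $\eta_1$-stable point yields a solution of LS.*

The proof approximates each term of (5) by a sum of functions $-c^2/(1+\ell(u)^2)$ with $\ell$ affine. Such a function is the minimum over $\zeta$ of the quartic $(1+\ell^2)\zeta^2-2c\zeta$. Details are in Appendix A.1.

**Rescaling.** For a dyadic $r\in(0,1]$, set
$$
r_i=r\Big(\frac{w(i)}{w_K}\Big)^{1/4},\qquad r_*=r\,w_K^{-1/4},\qquad x_i=r_iu_i,\qquad F(x)=\frac{r^4}{w_K}G(u).
$$
Then $F(x)=F_1(x)+F_2(x_1^2,\dots,x_m^2)$. By item 2, a monomial of degree $q$ has a coefficient of size at most $\mathrm{poly}\cdot r^{4-q}$. The coefficient of $x_i^4$ is at least $\kappa$. Since $w_K/r^4=w(i)/r_i^4$ and $r_i\ge r_*$,
$$
\begin{aligned}
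\|\nabla F(x)\|\le\eta\,r_*^3&\ \Longrightarrow\ |\partial_iG(u)|\le\eta\,w(i)\ \text{ for all } i,\\
\nabla^2F(x)\succeq-\eta\,r_*^2I&\ \Longrightarrow\ \nabla^2G(u)\succeq-\eta\operatorname{diag}(w(i)).
\end{aligned}\tag{8}
$$
These implications hold for every $\eta>0$ and for any two functions related by this change of scale.

**Proof of the lower bounds in Theorem 1.** It is enough to treat $D=2$. Take $n=2m$ and $p=m$. For $X\in\mathcal M$, put $c_i=X_{i,i}$ and $s_i=X_{m+i,i}$. Write $X=Z+O$, where $Z$ keeps these $2m$ entries and $O$ keeps the others. Define the quadratic
$$
f(X)=F_1(s)+F_2(2-2c_1,\dots,2-2c_m)+\Gamma\|O\|^2,
$$
so that $f(X_0)=0$. We choose, in this order, a large $\Gamma=\mathrm{poly}$, a small $r=1/\mathrm{poly}$ and a small $\varepsilon=r_*^3/\mathrm{poly}$. We divide $f$ by a factor $\mathrm{poly}$ to bring its coefficients into $[-1,1]$.

Let $X$ satisfy (3) for this instance. For the undivided $f$, this means $f(X)\le0$ and $\|\operatorname{Grad} f(X)\|\le\mathrm{poly}\cdot\varepsilon$.

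*The point is close to the torus $\{O=0\}$.* From $f(X)\le0$ we get $\Gamma\|O\|^2\le\mathrm{poly}$, so $\|O\|\le1/3$. The matrix $Z^\top Z$ is diagonal and $Z^\top O$ has zero diagonal. The off-diagonal part of $X^\top X=I$ therefore gives $\|\operatorname{sym}(Z^\top O)\|\le\frac12\|O\|^2$.

The tangent projection $\xi=O-X\operatorname{sym}(X^\top O)$ of $O$ thus satisfies $\|\xi-O\|\le\frac32\|O\|^2$ and $\|\xi\|\le\|O\|$. The first two terms of $f$ do not depend on $O$, so
$$
\langle\operatorname{Grad} f(X),\xi\rangle\ge2\Gamma\|O\|^2\big(1-\tfrac32\|O\|\big)-\mathrm{poly}\cdot\|O\|^2\ge\|O\|^2 .
$$
Hence $\|O\|\le\mathrm{poly}\cdot\varepsilon$.

Normalizing the columns of $Z$ gives a point $X'$ of the torus with $\|X-X'\|\le2\|O\|$. At $X'$, both $f$ and $\|\operatorname{Grad} f\|$ are at most $\mathrm{poly}\cdot\varepsilon$. If $X$ solves $\mathrm{Crit}_2$, we also have $\operatorname{Hess} f(X')\succeq-\mathrm{poly}\cdot\varepsilon^{2/3}I$.

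*On the torus, $f$ is a small distortion of $F$.* Write $(c_i,s_i)=(\cos\alpha_i,\sin\alpha_i)$ with $|\alpha_i|\le\pi$, and put $x_i=2\sin(\alpha_i/2)$. Then $f$ becomes
$$
\tilde F(x)=F_1\Big(\big(x_i\sqrt{1-x_i^2/4}\big)_i\Big)+F_2(x_1^2,\dots,x_m^2).
$$
At $X'$ we have $\kappa\|x\|_\infty^4\le\mathrm{poly}\cdot(r^2+\varepsilon)$, so $\|x\|_\infty\le1$. In this region the parametrization has bounded first and second derivatives.

Let $\tilde G(u)=w_Kr^{-4}\tilde F(x)$. By (2) and (8), the point $u$ corresponding to $X'$ is $(\eta_1/2)$-critical for $\tilde G$. In the second-order case it is $(\eta_1/2)$-stable.

The function $\tilde G$ is obtained from $G$ by replacing $u_i$ with $u_i\sqrt{1-r_i^2u_i^2/4}$ in $G_1$ only. At a coordinate of largest modulus, items 1 and 2 give
$$
|\partial_i\tilde G(u)|\ge w(i)\big(4\kappa\|u\|_\infty^3-\mathrm{poly}\cdot(1+\|u\|_\infty)\big).
$$
So $\|u\|_\infty\le\mathrm{poly}$, with a bound independent of $r$. At such a point, item 2 gives
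$$
|\partial_i(\tilde G-G)|\le\mathrm{poly}\cdot r^2w(i),\qquad |\partial_i\partial_j(\tilde G-G)|\le\mathrm{poly}\cdot r^2\min(w(i),w(j)).
$$
For small $r$, the point $u$ is therefore $\eta_1$-critical, or $\eta_1$-stable, for $G$.

*Conclusion.* Dividing the entries $s_i$ of the output by $r_i$ recovers $u$ with error less than $1/8$ in each coordinate. By Proposition 7, we obtain a solution of VL, or of LS in the second-order case. By (4),
$$
1/\varepsilon\le\mathrm{poly}\cdot T^{\frac34(1+12/\log_2B)} .
$$
Hence $\theta_{\rm VL}\le\frac34(1+12/\log_2B)\,e_1(2)$, and the same inequality holds for $\theta_{\rm LS}$ and $e_2(2)$. Letting $B\to\infty$ completes the proof. ∎

**Proof of Theorem 4.** For the first statement take $r=1$. The quartic $F$ is coercive, and its coefficients and the gap $F(0)-\inf F$ are at most $\mathrm{poly}$. Divide it by a factor $\mathrm{poly}$. Then apply (8), Proposition 7 and (4), and let $B\to\infty$.

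For the second statement write $D=2\nu+5$. Let $S(\xi)=c_\nu\int_0^\xi(1-\tau^2)^\nu d\tau$, normalized by $S(1)=1$. On the unit sphere of $\mathbb R^m\times\mathbb R$, consider
$$
f(x,\xi)=S(\xi)\,(F(x)-C),
$$
where $C=\mathrm{poly}$ is at least $1+\max_{\|x\|\le1}|F(x)|$. Since $f$ is odd in $\xi$, we may assume that $\xi\ge0$.

The bounds on the coefficients of $F$ give $Q=\mathrm{poly}$, with $Q\geq1$ independent of $r$, such that $\langle\nabla F(x),x\rangle\ge\kappa\|x\|^4/m$ whenever $\|x\|\ge Qr$. At such a point, the derivative of $f$ along the meridian is
$$
S'(\xi)\|x\|(C-F(x))+S(\xi)\,\xi\,\langle\nabla F(x),x/\|x\|\rangle .
$$
Both terms are nonnegative. The first is bounded below by a positive constant if $\|x\|\ge1/2$. Otherwise the second is at least $r^3/\mathrm{poly}$. For a small $\varepsilon=r_*^3/\mathrm{poly}$, all $\varepsilon$-critical points thus satisfy $\|x\|\le Qr$.

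In that region $S(\sqrt{1-\|x\|^2})=1+\mathcal O(\|x\|^{2\nu+2})$. In the chart $x$, the gradient of $f$ therefore differs from $\nabla F$ by at most $\mathrm{poly}\cdot r^{2\nu+1}$. This is at most $\eta_1r_*^3/2$ when $r^{2\nu-2}=w_K^{-3/4}/\mathrm{poly}$.

By (8) and Proposition 7, we then solve VL at an accuracy satisfying
$$
1/\varepsilon\le\mathrm{poly}\cdot w_K^{\frac34\cdot\frac{2\nu+1}{2\nu-2}}=\mathrm{poly}\cdot w_K^{\frac34\cdot\frac{D-4}{D-7}} .
$$
Normalize the coefficients, use (4), and let $B\to\infty$. ∎

## 6 Conclusion

For explicit polynomial problems on the Stiefel manifold, the best possible power of $1/\varepsilon$ in the running time is $4/3$. The upper bound and the reductions are unconditional. The value of the lower bound rests on A1–A2, or on any other assumption giving $\theta_{\rm VL}=1$. It applies to every algorithm, with or without retractions and whatever derivatives it uses.

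We have not optimized the polynomial factors in the dimension, and these favour inexpensive methods such as `landing` at moderate accuracy. The trade-off between the two exponents remains open. So does the exponent of narrower families of quadratics, such as the Procrustes problem.

## Appendix A. Supplementary proofs

### A.1 Proof of Proposition 7

We need an approximation result in one variable.

**Lemma 8.** *Let $Q\ge1$ and $\eta\in(0,1)$. Let $g\ge0$ be supported in $[-Q,Q]$, with $\|g\|_{C^3}\le Q$. There are numbers $c_\beta$ and affine functions $\ell_\beta$ such that*
$$
\Big\|g-\sum_\beta\frac{c_\beta^2}{1+\ell_\beta^2}\Big\|_{C^2(\mathbb R)}\le\eta .
$$
*The number of terms and all the coefficients are polynomially bounded in $Q/\eta$.*

**Proof.** Let $k_\delta(a)=\delta/(\pi(\delta^2+a^2))$ be the Poisson kernel. Splitting the convolution at $|a|=\sqrt\delta$ gives $\|g*k_\delta-g\|_{C^2}=\mathcal O(Q\sqrt\delta)$.

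Replace $\int g(a)k_\delta(x-a)\,da$ by a Riemann sum of mesh $h$. The error in $C^2(\mathbb R)$ is $\mathcal O(Q^2h\delta^{-4})$. Each term of the sum has the required form, with $\ell(x)=(x-a)/\delta$ and $c^2=hg(a)/(\pi\delta)$. Choose $\delta$ and then $h$. ∎

**Proof of Proposition 7.** We use the following observation several times. Consider a sum of $\mathrm{poly}$ terms $w\,\psi$, where $w$ is at most the weight of every variable of $\psi$, and $\|\psi\|_{C^2}\le\gamma$. Its $i$-th partial derivative is at most $\mathrm{poly}\cdot\gamma\,w(i)$ in absolute value. Its Hessian lies between $\pm\mathrm{poly}\cdot\gamma\operatorname{diag}(w(i))$.

*Step 1: a rational approximation.* Consecutive weights differ by a factor of at most $\mathrm{poly}$. So $E$ is a sum of $\mathrm{poly}$ terms $w\psi$, where $\psi$ depends on at most six variables and $w$ is the smallest of their weights. The $C^{20}$ norm of $\psi$ on the unit neighbourhood of $\mathcal D$ is at most $\mathrm{poly}$.

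Multiply $\psi$ by a cutoff in its own variables and truncate its Fourier series on a larger box. This approximates $\psi$ in $C^2(\mathcal D)$, to any prescribed accuracy $1/\mathrm{poly}$, by a sum of $\mathrm{poly}$ terms $A\cos\ell(u)$. Here $0\le A\le\mathrm{poly}$, and $\ell$ is affine with coefficients at most $\mathrm{poly}$.

Write $A\cos\ell=A-A(1-\cos\ell)$. Cut off $A(1-\cos)$ outside the range of $\ell$ on $\mathcal D$, and apply Lemma 8. Up to an additive constant, we obtain an approximation of $E$ on $\mathcal D$ of the form
$$
E_0=-\sum_\beta \frac{\bar w_\beta c_\beta^2}{1+\ell_\beta(u)^2}.
$$
Each $\bar w_\beta$ is one of the weights, and is at most the weight of every variable of $\ell_\beta$. On the whole space, $|\partial_iE_0|\le\Lambda\,w(i)$ for some $1\le\Lambda=\mathrm{poly}$.

Take the wall $W$ given by $b_i(u_i)=\Lambda u_i^4\chi(|u_i|-R_i)$. The function $\Lambda u_i^4-b_i(u_i)$ is nonnegative and compactly supported, so Lemma 8 approximates it on all of $\mathbb R$. After enlarging the index set, we get an approximation of $E_0+W$ on the whole space:
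$$
E_1(u)=\Lambda\sum_iw(i)u_i^4-\sum_\beta\frac{\bar w_\beta c_\beta^2}{1+\ell_\beta(u)^2}.
$$
If $|u_i|>R_i+1$, the wall dominates and $|\partial_iE_1|\ge w(i)$. Let $\eta$ be as in Proposition 6. With sufficiently accurate approximations, every $(\eta/2)$-critical point of $E_1$ therefore lies in $\mathcal D$ and is $\eta$-critical for $E+W$. The same holds for stable points.

All the parameters are needed only to accuracy $1/\mathrm{poly}$. They can be computed by quadrature in polynomial time and taken rational.

*Step 2: a quartic.* For each $\beta$, introduce variables $v_\beta$ and $\zeta_\beta$ of weight $\bar w_\beta$. Up to its constant term, define
$$
G=\Lambda\sum_iw(i)u_i^4+\sum_\beta \bar w_\beta\Big[\kappa^{-1}(v_\beta-\ell_\beta(u))^2+(1+v_\beta^2)\zeta_\beta^2-2c_\beta\zeta_\beta+\kappa(v_\beta^4+\zeta_\beta^4)\Big].
$$
We take $\eta_1=\kappa$, with $\kappa=1/\mathrm{poly}$ small. Items 1 and 2 are clear. In the rest of the proof, $\mathrm{poly}$ does not depend on $\kappa$.

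At a $\kappa$-critical point of $G$, dropping the index $\beta$, we have
$$
|2(1+v^2)\zeta+4\kappa\zeta^3-2c|\le\kappa,\qquad|2\kappa^{-1}(v-\ell)+2v\zeta^2+4\kappa v^3|\le\kappa. \tag{9}
$$
The first inequality gives $|\zeta|\le(|c|+1)/(1+v^2)$, and the second gives $|v|\le|\ell|+1$. Substituting the second into the derivative with respect to $u_i$,
$$
\partial_{u_i}G=4\Lambda w(i)u_i^3+\sum_\beta \bar w_\beta\big(2v_\beta\zeta_\beta^2+4\kappa v_\beta^3+\mathcal O(\kappa)\big)\,\partial_i\ell_\beta. \tag{10}
$$
At a coordinate of $u$ of largest modulus, this yields $\|u\|_\infty^3\le\mathrm{poly}\cdot(1+\kappa\|u\|_\infty^3)$. For small $\kappa$, all variables are therefore bounded by $\mathrm{poly}$.

Put $\zeta^*(v)=c/(1+v^2)$. By (9),
$$
|v-\ell|+|\zeta-\zeta^*(\ell)|\le\mathrm{poly}\cdot\kappa. \tag{11}
$$
Since $2\ell\,\zeta^*(\ell)^2$ is the derivative of $-c^2/(1+\ell^2)$, equations (10) and (11) show that $u$ is $(\mathrm{poly}\cdot\kappa)$-critical for $E_1$.

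Suppose now that the point is $\kappa$-stable. Extend any direction $\dot u$ by $\dot v=\langle\nabla\ell,\dot u\rangle$ and $\dot\zeta=(\zeta^*)'(\ell)\,\dot v$. The terms with the factor $\kappa^{-1}$ have zero second derivative in this direction.

Let $g(v,\zeta)=(1+v^2)\zeta^2-2c\zeta$. Since $\partial_\zeta g(v,\zeta^*(v))=0$, the Hessian of $g$ at $(\ell,\zeta^*(\ell))$ in the direction $(\dot v,\dot\zeta)$ equals $\dot v^2$ times the second derivative of $-c^2/(1+\ell^2)$.

The weighted squared norm of the extended direction is at most $\mathrm{poly}\cdot\sum_iw(i)\dot u_i^2$. Using (11), we obtain
$$
\nabla^2E_1(u)\succeq-\mathrm{poly}\cdot\kappa\operatorname{diag}(w(i)).
$$
Choose $\kappa$ so that $\mathrm{poly}\cdot\kappa\le\eta/2$. Step 1 and Proposition 6 then give item 3. ∎

### A.2 Proof of Theorem 2

The notation in this subsection is local. We use the incremental form, due to Choudhuri et al. (2019), of the sum-check protocol of Lund et al. (1992). We run it with a constant number of rounds over a large alphabet.

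Suppose that VL instances of bit length $s$ can be solved in time $\mathcal O(s^{c}T^\theta)$, with $\theta<1$. By repetition, we may assume a success probability of at least $9/10$.

*Arithmetization.* Let $\Phi$ be a $k$-CNF formula on $n$ variables. Fix a large constant $m$, and pad $n$ to a multiple of $m$. Put $h=2^{n/m}$ and $H=\{0,\dots,h-1\}$. Identify assignments with points of $H^m$.

Each bit of an element of $H$ is interpolated by a polynomial of degree less than $h$. Multiplying the arithmetized clauses gives a polynomial $g$ in $m$ variables, of degree at most $d=|\Phi|h$ in each, which equals $\Phi$ on $H^m$.

With $\delta$ as in A2, put
$$
\lambda_l=\Big\lceil\Big(n^2+\sum_{i<l}\lambda_i\Big)^{1/\delta}\Big\rceil,\qquad l=1,\dots,m .
$$
These numbers are polynomial in $n$. Work over a prime field $\mathbb F$ of size between $2^{\lambda_m}$ and $2^{\lambda_m+1}$. Sample independent functions $\mathsf{Hash}_l$ with parameters $\lambda_l$. They take univariate polynomials of degree at most $d$ as inputs, and their outputs are read as elements of $\mathbb F$.

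Take $t$ polynomial in $d\log|\mathbb F|$, and large enough for a circuit that subtracts a fixed polynomial from its input and returns the root of a prescribed rank. Such circuits exist because roots can be found in randomized polynomial time.

*Certificates.* For a prefix $\beta\in\mathbb F^j$, let
$$
V(\beta)=\sum_{a\in H^{m-j}}g(\beta,a),
$$
and, if $j<m$, let $g_\beta(\cdot)=V(\beta,\cdot)$. The value at the empty prefix is the number of satisfying assignments.

A *certificate for $\beta$* is a list $(v,p_{j+1},\dots,p_m)$, where $v\in\mathbb F$ and the $p_l$ are polynomials of degree at most $d$. Put $c_l=\mathsf{Hash}_l(p_l)$. The certificate is accepted if
$$
v=\sum_{a\in H}p_{j+1}(a),\qquad p_l(c_l)=\sum_{a\in H}p_{l+1}(a)\quad(j<l<m),\qquad p_m(c_m)=g(\beta,c_{j+1},\dots,c_m).
$$
For $j=m$, it is accepted if $v=g(\beta)$. The *honest* certificate has $v=V(\beta)$ and $p_l=g_{(\beta,c_{j+1},\dots,c_{l-1})}$. It is always accepted.

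*The line.* The honest certificate for $\beta\in\mathbb F^j$, with $j<m$, is computed by $d+2$ recursive calls. First compute the certificates for $(\beta,0),\dots,(\beta,d)$, and interpolate $g_\beta$ from their values. Then compute the certificate for $(\beta,\mathsf{Hash}_{j+1}(g_\beta))$. Its polynomials, preceded by $\sum_{a\in H}g_\beta(a)$ and $g_\beta$, form the certificate for $\beta$.

The recursion tree of the empty prefix has $T=(d+2)^m$ leaves. After $i<T$ leaves, let the state be the list of certificates returned to the calls that are still open. Their number at each depth is given by the digits of $i$ in base $d+2$. After $T$ leaves, the state is the certificate of the empty prefix. We use a canonical encoding of fixed length.

The circuit $\mathsf{Ver}$ checks the format, recomputes the prefixes from $i$ and the stored values, and checks every stored certificate. The circuit $\mathsf{Next}$ evaluates one leaf and closes the completed calls. The instance satisfies
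$$
s\le h^{C}n^{\mathcal O_{m,k}(1)},\qquad T\le2^nn^{\mathcal O_{m,k}(1)},
$$
where $C$ does not depend on $m$ or $k$.

*Soundness.* Honest states are accepted, and $\mathsf{Next}$ maps each honest state to the following one. So a solution of VL either is the honest final state, or contains an accepted state that is not honest.

In the second case, some stored certificate is accepted but not honest. Take the last $l$ for which $p_l\ne g_{\beta'}$, where $\beta'=(\beta,c_{j+1},\dots,c_{l-1})$. The next acceptance equation gives $p_l(c_l)=g_{\beta'}(c_l)$. Thus $\mathsf{Hash}_l(p_l)$ is a root of the nonzero polynomial $p_l-g_{\beta'}$.

For large $n$, the $i$-th coordinate of $\beta'$ is an integer below $2^{\lambda_i}$. So there are at most $2^{\sum_{i<l}\lambda_i}$ possible prefixes.

Fix $l$, the prefix $\beta'$, the rank of the root, and the position of $p_l$ in the output. For every choice of the other keys and of the coins of the solver, the whole computation is a circuit of size $2^{\mathcal O(n)}$ in the $l$-th key. By A2, the event just described has probability at most $2^{-\lambda_l^\delta}$. A union bound shows that the second case has probability at most $2^{\mathcal O(n)-n^2}$.

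We therefore count the satisfying assignments of $\Phi$, with bounded error, in time
$$
2^{(\theta+cC/m)n}\,n^{\mathcal O_{m,k}(1)} .
$$
Choose $m$, independently of $k$, so that $\theta+cC/m<1$. This contradicts A1. Hence $\theta_{\rm VL}=1$, and so $\theta_{\rm LS}=1$. ∎
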